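\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\eps}{\varepsilon}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\tM}{\widetilde{M}}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\title{All trees are almost graceful}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an asymptotic form of the Graceful Tree Conjecture with no assumption on the degrees. The vertices of every tree with $n$ edges can be labelled with distinct integers between $0$ and $n+O(n^{0.995})$ so that the absolute differences along the edges are distinct. More strongly, every such tree is a subtree of a graceful tree with $n+O(n^{0.995})$ edges. For arbitrary trees, no bound of the form $(2-\eps)n$ was known in either problem. This answers questions of Van Bussel, of Letzter, Pokrovskiy, and Williams, and of Okechukwu. The proof adapts the alarm clocks that Ferber and Samotij used to pack trees in random graphs.
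\end{abstract}

\section{Introduction}

A \emph{labelling} of a tree $T$ is a map $f$ from $V(T)$ to the nonnegative integers, and the \emph{length} of an edge $uv$ under $f$ is $|f(u)-f(v)|$. We call $f$ \emph{rainbow} if no two vertices have the same label and no two edges have the same length. A rainbow labelling of a tree with $n$ edges is \emph{graceful} if its labels are $0,\dotsc,n$, and a tree is graceful if it has such a labelling. The central problem about graph labellings is the following Graceful Tree Conjecture, which dates from 1967.

\begin{conjecture}[\cite{Rosa}]
\label{conj:gtc}
Every tree is graceful.
\end{conjecture}

The conjecture arose as an approach to Ringel's tree packing conjecture. The latter has now been proved for large trees~\cite{KS,MPS}, but Conjecture~\ref{conj:gtc} remains open. It is known for caterpillars~\cite{Rosa}, for trees of diameter at most five~\cite{HH}, and for many other special families, see~\cite{Gallian}.

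Work on arbitrary trees has focused on relaxations. Let $g(T)$ be the least $N$ such that $T$ has a rainbow labelling with labels in $\{0,\dotsc,N\}$, and let $g^*(T)$ be the least number of edges in a graceful tree containing $T$. If $T$ has $n$ edges, then $n\le g(T)\le g^*(T)$, and Conjecture~\ref{conj:gtc} says that both parameters equal $n$. In 2002, Van Bussel~\cite{VB} showed that $g(T)\le 2n-\operatorname{diam}(T)$ and asked whether $g(T)\le(2-\eps)n$ for some absolute $\eps>0$. Barrientos and Krop~\cite{BK} confirmed this for lobsters. Sethuraman, Ragukumar, and Slater~\cite{SRS} proved that $g^*(T)<4n$. Very recently, Okechukwu~\cite{Ok} improved this to $2n-\operatorname{diam}(T)$ and asked whether $g^*(T)\le(2-\eps)n+O(1)$.

There are two asymptotic results. Adamaszek, Allen, Grosu, and Hladk\'y~\cite{AAGH} proved that $g(T)=(1+o(1))n$ when the maximum degree of $T$ is $o(n/\log n)$. Letzter, Pokrovskiy, and Williams~\cite{LPW} dealt with all trees, but allowed lengths to repeat. They showed that some bijection from $V(T)$ to $\{0,\dotsc,n\}$ produces $(1-o(1))n$ distinct lengths, improving on the bound $5n/7$ of Rosa and \v{S}ir\'a\v{n}~\cite{RS}. As the next step towards Conjecture~\ref{conj:gtc}, they proposed the following common strengthening of the two results.

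\begin{problem}[{\cite[Section~1.1]{LPW}}]
\label{prob}
Show that every tree $T$ with $n$ edges satisfies $g(T)=(1+o(1))n$.
\end{problem}

In this paper, we solve Problem~\ref{prob}. Our first theorem bounds the larger parameter $g^*$, so it also answers Van Bussel's question for large trees and Okechukwu's question.

\begin{theorem}
\label{thm:super}
Let $n$ be sufficiently large, let $T$ be a tree with $n$ edges, and let $v_0\in V(T)$. Then $T$ is a subtree of a tree with at most $n+20n^{0.995}$ edges that has a graceful labelling in which $v_0$ receives the label $0$. In particular,
\[
g(T)\le g^*(T)\le n+20n^{0.995}.
\]
\end{theorem}

Instead of enlarging the range, one may allow repeated lengths or repeated labels. These are the other two relaxations considered in~\cite{VB}, and our second theorem covers both. Part~\ref{it:edge} gives the theorem of~\cite{LPW} a power-saving error term. In the setting of part~\ref{it:vertex}, Van Bussel obtained about $n/2$ distinct labels.

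\begin{theorem}
\label{thm:relax}
Let $n$ be sufficiently large. Every tree $T$ with $n$ edges has
\begin{enumerate}[label={\rm(\roman*)}]
\item\label{it:edge} a bijective labelling $V(T)\to\{0,\dotsc,n\}$ with at least $n-41n^{0.995}$ distinct lengths, and
\item\label{it:vertex} a labelling $V(T)\to\{0,\dotsc,n\}$ whose lengths are exactly $1,\dotsc,n$ and which uses at least $n-41n^{0.995}$ distinct labels.
\end{enumerate}
\end{theorem}

Both theorems rest on a technical result, which turns a random labelling that uses no label or length too often \emph{on average} into a rainbow labelling. To state it, fix $N$ and write $[N]=\{1,\dotsc,N\}$. There are $2N$ \emph{resources}: the labels $1,\dotsc,N$ and the lengths $\hat1,\dotsc,\hat N$. For distinct $x,y\in[N]$, put
\[
S(y,x)=\big\{x,\widehat{|x-y|}\big\}\qquad\text{and}\qquad S(0,x)=\{x\}.
\]
Let $F$ be a rooted forest. A vertex labelled $x$ whose parent is labelled $y$ \emph{consumes} the resources in $S(y,x)$. For a root, we take $y=0$.

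A \emph{scheme} on $F$ assigns to each vertex $v$ a nonempty list $L_v\subseteq[N]$ and, for every $y\in Y_v$, a probability distribution $q_v(y,\cdot)$ on $L_v\setminus\{y\}$. Here $Y_v=\{0\}$ if $v$ is a root, and $Y_v=L_u$ if $v$ has parent $u$. Thus a scheme describes a random labelling, generated from the roots downwards. The \emph{pool} of $v$ is the union of all sets $S(y,x)$ with $y\in Y_v$ and $q_v(y,x)>0$. The \emph{load} of $v$ on a resource $r$ is
\[
\lambda_v(r)=
\begin{cases}
\displaystyle\sum_{x\colon r\in S(0,x)}q_v(0,x), & \text{if $v$ is a root},\\[16pt]
\displaystyle\max_{z\in Y_u}\ \sum_{y,x\colon r\in S(y,x)}q_u(z,y)\,q_v(y,x), & \text{if $v$ has parent $u$}.
\end{cases}
\]
This is the probability that $v$ consumes $r$, for the worst label of its grandparent if it has one.

\begin{theorem}
\label{thm:main}
Let $N$ be sufficiently large and let $N^{-1/23}\le\eps\le(\log N)^{-2}$. Let $F$ be a rooted forest with at most $N$ vertices, each having at most $\eps^{23}N$ children. Suppose that a scheme on $F$ has the following properties.
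\begin{enumerate}[label={\rm(S\arabic*)}]
\item\label{S1} Adjacent vertices have disjoint pools.
\item\label{S2} All values of $q_v$ are at most $\eps^{20}$ if $v$ is a root, and at most $\eps^{-3}/N$ otherwise.
\item\label{S3} $\sum_v\lambda_v(r)\le1-\eps$ for every resource $r$.
\end{enumerate}
Let $\cA$ be a family of at most $2N$ sets of resources, each of size at least $\eps^{-20}$. Then $F$ has a labelling in which every vertex consumes only resources from its pool, no resource is consumed twice, and at least $\eps|A|/4$ elements of each $A\in\cA$ are not consumed.
\end{theorem}

The proof of Theorem~\ref{thm:main} is based on the alarm clocks of Ferber and Samotij~\cite{FS}, which grew out of the online sprinkling method of Ferber and Vu~\cite{FV}. In~\cite{FS}, every edge of the host graph has a clock, which runs while the edge is on offer, and the packing problem reduces to bounding the total running time of each clock. We give a clock to every resource. The new difficulty is that a label and a length must be taken together, so the speed of one clock depends on the readings of others. We choose the speeds so that the relevant quantities are nearly martingales. Similar martingale weights were used for online edge colouring by Blikstad, Svensson, Vintan, and Wajc~\cite{BSVW}.

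To build a scheme, we cut the tree into small pieces and place each piece in a pair of intervals symmetric about $N/2$. This device is taken from~\cite{AAGH}. We also treat the vertices of large degree as if they were a single vertex, an idea that appears in~\cite{LPW}. To do so without repeating any length, we label these vertices with multiples of a prime $p$ and reserve a private set of residues modulo $p$ for the children of each of them. This allows us to label the vertices of large degree \emph{last}.

\subsection{Outline of the paper}

Section~\ref{sec:pre} contains two concentration inequalities and three short lemmas. In Section~\ref{sec:der}, we deduce Theorems~\ref{thm:super} and~\ref{thm:relax} from Theorem~\ref{thm:main}. In Section~\ref{sec:main}, we prove Theorem~\ref{thm:main} by analysing a randomised labelling algorithm, with Lemma~\ref{lem:key} as the main estimate. Section~\ref{sec:rem} discusses what remains open.

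\section{Preliminaries}
\label{sec:pre}

All intervals are intervals of integers, and $a=b\pm c$ means that $|a-b|\le c$.

\subsection{Concentration results}

The first inequality is a special case of Freedman's inequality~\cite{Fr}, because the sum of the conditional variances in it is at most $a\mu$. The second is McDiarmid's inequality~\cite{McD}.

\begin{lemma}
\label{lem:freedman}
Let $\xi_1,\dotsc,\xi_k$ be adapted to a filtration $(\FF_i)$. Suppose that $0\le\xi_i\le a$ and $\sum_i\Ex[\xi_i\mid\FF_{i-1}]\le\mu$ always hold. Then for $0<t\le\mu$,
\[
\Pr\bigg(\max_j\Big|\sum_{i\le j}\big(\xi_i-\Ex[\xi_i\mid\FF_{i-1}]\big)\Big|\ge t\bigg)\le2\exp\left(-\frac{t^2}{4a\mu}\right).
\]
\end{lemma}

\begin{lemma}
\label{lem:mcd}
Let $X$ be a function of finitely many independent random variables, and suppose that changing the $i$th variable changes $X$ by at most $a_i$. Then $\Pr(|X-\Ex X|\ge t)\le2\exp\big(-2t^2/\sum_ia_i^2\big)$ for all $t>0$.
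\end{lemma}

\subsection{Partitioning trees}

Both parts of the next lemma are folklore. Variants of them appear in~\cite{AAGH} and~\cite{FS}, respectively.

\begin{lemma}
\label{lem:cut}
Let $k\ge1$.
\begin{enumerate}[label={\rm(\roman*)}]
\item\label{cut1} If a rooted forest has at most $n$ vertices, each with at most $\Delta$ children, then one can delete at most $n/k$ edges so that every component has at most $1+k\Delta$ vertices.
\item\label{cut2} If $k$ is an integer, then every tree with at least $k$ edges is the union of two subtrees $T_1$ and $T_2$ with exactly one common vertex such that $k\le e(T_2)\le2k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) As long as some non-root vertex has at least $k$ descendants, counting itself, take a lowest such vertex, delete the edge to its parent, and set its subtree aside. Each subtree set aside has between $k$ and $1+k\Delta$ vertices. Each component that remains at the end has at most $1+k\Delta$ vertices.

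(ii) Root the tree and let $v$ be a lowest vertex with at least $k$ edges below it. Each branch hanging from $v$ has at most $k$ edges. Form $T_2$ by collecting such branches until it has at least $k$ edges, and let $T_1$ consist of $v$ and the remaining edges.
\end{proof}

\subsection{A quasirandom colouring of the residues}

The \emph{density} of a $p$-periodic set of integers is the proportion of residues modulo $p$ that it contains.

\begin{lemma}
\label{lem:colour}
Let $p$ be a sufficiently large prime, let $\TT$ be a set of size at most $p$, and let $(\sigma_t)_{t\in\TT}$ be nonnegative reals with sum at most $1$. There is a map $\tau\colon\mathbb Z\to\TT\cup\{*\}$, with $\tau(0)=*$ and $\tau(-y)=\tau(y)=\tau(y+p)$ for all $y$, that has the following property. If $1\le k\le3$, the integers $a_1,\dotsc,a_k$ are distinct modulo $p$, and $t_1,\dotsc,t_k\in\TT$, then the set
\begin{equation}
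\label{eq:pattern}
\{y\colon\tau(y-a_j)=t_j\text{ for all }j\in[k]\}
\end{equation}
has density $\sigma_{t_1}\dotsm\sigma_{t_k}\pm p^{-1/2}\log p$.
\end{lemma}

\begin{proof}
Colour the pairs $\{y,-y\}$ of nonzero residues independently, using $t$ with probability $\sigma_t$ and $*$ with the remaining probability. For all but at most six residues $y$, the residues $y-a_j$ are nonzero and lie in distinct pairs. Hence the expected number of residues in~\eqref{eq:pattern} is $p\sigma_{t_1}\dotsm\sigma_{t_k}\pm6$. Recolouring one pair changes this number by at most six. By Lemma~\ref{lem:mcd}, each of the at most $3p^6$ required estimates fails with probability $\exp(-\Omega((\log p)^2))$.
\end{proof}

\subsection{Completing a rainbow labelling}

We shall pass from $g$ to $g^*$ by attaching each missing label to a smaller label. An attachment rule of this kind was used by Sethuraman and Ragukumar, see~\cite[Section~3]{Ok}.

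\begin{lemma}
\label{lem:complete}
Suppose that a tree $T'$ has a rainbow labelling in $\{0,\dotsc,N\}$ that uses the label $0$. Suppose also that for each $d\in[N]$, the number of vertices with label at least $d$ does not exceed the number of edges with length at least $d$. Then the labelled tree $T'$ extends to a gracefully labelled tree with $N$ edges.
\end{lemma}

\begin{proof}
Let $k=N-e(T')$. Let $x_1<\dots<x_k$ be the missing labels and let $d_1<\dots<d_k$ be the missing lengths in $[N]$. By assumption, $[d_i,N]$ contains at least as many missing labels as missing lengths, so $x_i\ge d_i$. For $i=1,\dotsc,k$ in turn, attach a new leaf labelled $x_i$ to the vertex labelled $x_i-d_i$. That vertex exists, since all labels smaller than $x_i$ are in use by then.
\end{proof}

\section{Derivation of Theorems~\ref{thm:super} and~\ref{thm:relax}}
\label{sec:der}

\begin{proof}[Derivation of Theorem~\ref{thm:relax} from Theorem~\ref{thm:super}]
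Apply Lemma~\ref{lem:cut}\ref{cut2} with $k=\lceil20n^{0.995}\rceil$ and let $v_0$ be the common vertex of $T_1$ and $T_2$. Since $n-2k\le e(T_1)\le n-k$, Theorem~\ref{thm:super} gives a rainbow labelling of $T_1$ in $\{0,\dotsc,n\}$ in which $v_0$ is labelled $0$. Any extension of it to a bijection proves~\ref{it:edge}.

For~\ref{it:vertex}, note that exactly $e(T_2)$ lengths in $[n]$ are missing. Assign them in decreasing order to the edges of $T_2$, taken in breadth-first order from $v_0$. If the path from $v_0$ to a vertex of $T_2$ carries the lengths $d_1>\dots>d_j$, then give this vertex the label $d_1-d_2+\dots+(-1)^{j-1}d_j$, which lies in $[0,n]$. Every edge of $T_2$ now has its assigned length.
\end{proof}

\begin{proof}[Derivation of Theorem~\ref{thm:super} from Theorem~\ref{thm:main}]
Let $\eps=n^{-0.01}$, let $p$ be a prime between $n^{0.6}$ and $2n^{0.6}$, and let $\ell$ be the least multiple of $p$ that is at least $\eps n$. Put
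\[
s=\lceil6\sqrt\eps\,n\rceil,\qquad m=n+s,\qquad\text{and}\qquad N=m+2s+2\ell-1,
\]
so that $N\le n+20n^{0.995}$. Root $T$ at $v_0$. The \emph{hubs} are $v_0$ and all vertices with more than $n^{0.77}$ children. Their number $K$ is at most $2n^{0.23}$. Let $F$ be the rooted forest obtained by deleting the hubs. It has at most $n$ vertices, each with at most $n^{0.77}\le\eps^{23}N$ children.

We first label $F$, then label the hubs, and finally extend $T$ to a graceful tree with $N$ edges.

\medskip\noindent\textbf{Stage 1.}
We give each vertex $v$ of $F$ a \emph{type} $t(v)$. If $v$ is a root of $F$, then $t(v)$ is its parent in $T$, which is a hub. Otherwise, $t(v)\in\{0,1,2\}$ is the distance from $v_0$ to $v$ modulo $3$. Note that the type of $v$ differs from the types of its parent and its grandparent in $F$.

Let $\TT$ consist of $0$, $1$, $2$, and the hubs. For $t\in\TT$, let $n_t$ be the number of vertices of type $t$ and set
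\[
\sigma_t=(1+2\eps)\frac{n_t}{m}+\eps_t,\qquad\text{where}\qquad
\eps_t=\begin{cases}\eps,&\text{if $t\in\{0,1,2\}$},\\ \eps/K,&\text{if $t$ is a hub}.\end{cases}
\]
Then $\sum_t\sigma_t\le n/m+6\eps<1$, so Lemma~\ref{lem:colour} supplies a map $\tau$. We say that the label $x$ and the length $\hat x$ have type $\tau(x)$. If at most one of $t_1,\dotsc,t_k$ is a hub, then $\sigma_{t_1}\dotsm\sigma_{t_k}\ge\eps^3/K\ge n^{-0.26}/2$, whereas $p^{-1/2}\log p\le n^{-0.3}\log n$. In this case, therefore,
\begin{equation}
\label{eq:density}
\text{the set~\eqref{eq:pattern} has density }(1\pm\eps^3)\,\sigma_{t_1}\dotsm\sigma_{t_k}.
\end{equation}

Next, we choose for each $v\in V(F)$ an interval $J_v$ with $2\ell$ elements. Given such intervals, define
\[
\omega_v(x)=\frac{\ind[x\in J_v]}{2\ell}\qquad\text{and}\qquad
\omega_v(\hat d)=\frac{|\{(y,x)\in J_u\times J_v\colon|x-y|=d\}|}{4\ell^2},
\]
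where $u$ is the parent of $v$. If $v$ is a root of $F$, we put $\omega_v(\hat d)=0$ instead. In all cases, $0\le\omega_v(r)\le1/\ell$.

\begin{claim}
\label{cl:windows}
One can choose the intervals $J_v\subseteq(s,N-s]$ so that for every $t\in\TT$ and every resource $r$,
\[
\sum_{v\colon t(v)=t}\omega_v(r)\le\frac{n_t}{m}+2\eps\eps_t.
\]
\end{claim}

\begin{proof}
By Lemma~\ref{lem:cut}\ref{cut1}, deleting at most $\eps^3n$ edges splits $F$ into \emph{pieces} with at most $2n^{0.8}$ vertices each. The interval $[s+\ell,N-s-\ell]$ has $m$ elements and is invariant under $z\mapsto N-z$. For each piece $C$, pick an element $z_C$ of this interval uniformly and independently. Put $z_v=z_C$ on one class of the bipartition of $C$ and $z_v=N-z_C$ on the other, and let $J_v=(z_v-\ell,z_v+\ell]$.

Fix $t$ and $r$. The vertices that were cut from their parents have types in $\{0,1,2\}$, and together they contribute at most $\eps^3n/\ell\le\eps^2$ to the sum. Let $X$ be the contribution of the other vertices of type $t$. It suffices to show that $X\le n_t/m+\eps\eps_t$.

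For each of these vertices $v$, the value $\omega_v(r)$ depends only on $z_C$ for the piece $C$ containing $v$. We claim that $\Ex[\omega_v(r)]\le1/m$. This is clear if $r$ is a label or $v$ is a root. Otherwise, let $r=\hat d$ and let $u$ be the parent of $v$. Then $\Ex[\omega_v(r)]=\Pr(|N-2z_u+b-a|=d)$, where $a$ and $b$ are independent uniform elements of $(-\ell,\ell]$. The number $N+b-a$ has the parity of $d$ with probability $1/2$, and then at most two values of $z_u$ satisfy the equation. This gives the claimed bound, and so $\Ex X\le n_t/m$.

We now apply Lemma~\ref{lem:mcd}. If $t\in\{0,1,2\}$, we may take $a_C=|C|/\ell$, so that $\sum_Ca_C^2\le2n^{-0.18}$, while $\eps\eps_t=n^{-0.02}$. If $t$ is a hub, then each piece has at most one vertex of type $t$. We may then take $a_C=1/\ell$, so that $\sum_Ca_C^2\le n^{-0.98}$, while $\eps\eps_t\ge n^{-0.25}/2$. In both cases, $\Pr(X>n_t/m+\eps\eps_t)\le\exp(-n^{0.1})$. A union bound over $t$ and $r$ finishes the proof.
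\end{proof}

Fix such intervals and define a scheme as follows. For a vertex $v$ of type $t$, let
\[
L_v=\{x\in J_v\colon\tau(x)=t\}.
\]
If $v$ is a root of $F$, let $q_v(0,\cdot)$ be uniform on $L_v$. Otherwise, for $y\in Y_v$, let $q_v(y,\cdot)$ be uniform on $\{x\in L_v\colon\tau(x-y)=t\}$. In the second case, $y$ is not divisible by $p$, because $\tau(y)\ne*$. As $p$ divides $|J_v|$, it follows from~\eqref{eq:density} that these two kinds of distributions have supports of size
\begin{equation}
\label{eq:support}
(1\pm\eps^3)\,2\ell\sigma_t\qquad\text{and}\qquad(1\pm\eps^3)\,2\ell\sigma_t^2,
\end{equation}
respectively.

\begin{claim}
This scheme satisfies \ref{S1}--\ref{S3}.
\end{claim}

\begin{proof}
Every resource in the pool of $v$ has type $t(v)$, which gives~\ref{S1}. The first quantity in~\eqref{eq:support} is at least $\ell\eps/K\ge\eps^{-20}$. The second, in which $t\in\{0,1,2\}$, is at least $1.9\eps^3n\ge\eps^3N$. This gives~\ref{S2}.

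For~\ref{S3}, it is enough to consider a resource $r$ of some type $t\in\TT$ and the vertices $v$ of the same type, as all other loads vanish. We shall show that
\begin{equation}
\label{eq:load}
\lambda_v(r)\le\frac{1+\eps^2}{\sigma_t}\left(\omega_v(r)+\frac{p}{\ell^2}\right).
\end{equation}
For roots, this follows from~\eqref{eq:support}. Suppose that $v$ has parent $u$ in $F$, fix $z\in Y_u$, and draw $y$ from $q_u(z,\cdot)$. Then $y$ is uniform on the set of elements of $J_u$ that satisfy $\tau(y)=t(u)$ and, if $u$ is not a root, also $\tau(y-z)=t(u)$.

Let $a$ be any integer with $\tau(a)=t$. Then $a$ is not congruent to $0$ or to $z$ modulo $p$, since either $z=0$ or $\tau(z)$ is the type of the grandparent of $v$. By~\eqref{eq:density}, adding the condition $\tau(y-a)=t$ to the conditions above multiplies the density by at most $(1+3\eps^3)\sigma_t$. Hence, for every interval $I$,
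\begin{equation}
\label{eq:parent}
\Pr\big(y\in I\text{ and }\tau(y-a)=t\big)\le(1+3\eps^3)\,\sigma_t\cdot\frac{|I\cap J_u|+p}{2\ell}.
\end{equation}
Moreover, by~\eqref{eq:support}, all values of $q_v$ are at most $(1+2\eps^3)/(2\ell\sigma_t^2)$.

If $r$ is a label $x$, then $v$ can consume $r$ only if $x\in J_v$ and $\tau(y-x)=t$. So~\eqref{eq:load} follows from~\eqref{eq:parent} with $a=x$ and $I=J_u$. If $r=\hat d$, then $v$ must receive the label $y-a$ for some $a\in\{d,-d\}$, which requires $y\in J_v+a$ and $\tau(y-a)=t$. We apply~\eqref{eq:parent} with $I=J_v+a$ for both values of $a$. The two numbers $|I\cap J_u|$ add up to $4\ell^2\omega_v(r)$, and~\eqref{eq:load} follows again.

Finally, $np/\ell^2\le2n^{-0.38}\le\eps\eps_t$. Therefore, \eqref{eq:load} and Claim~\ref{cl:windows} give
\[
\sum_v\lambda_v(r)\le(1+\eps^2)\cdot\frac{n_t/m+3\eps\eps_t}{(1+2\eps)n_t/m+\eps_t}\le\frac{1+\eps^2}{1+2\eps}\le1-\eps.\qedhere
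\]
\end{proof}

Let $R=\lceil n^{0.25}\rceil$ and note that $R\ge\eps^{-20}$ and $Rp<s$. Let $\cA$ consist of all $R$-term arithmetic progressions in $[N]$ with difference $p$, each taken once as a set of labels and once as a set of lengths. Theorem~\ref{thm:main} gives a labelling $f$ of $F$, with labels in $(s,N-s]$, in which no resource is consumed twice and each vertex consumes only resources of its own type. Furthermore, each member of $\cA$ contains at least $\eps R/4>3K$ unconsumed resources.

\medskip\noindent\textbf{Stage 2.}
We shall give the hubs distinct labels from $\{0,p,2p,\dotsc,Rp\}$. These are smaller than all labels in $F$. The edges of $T$ are of three kinds:
\begin{enumerate}[label=(\alph*)]
\item\label{ka} the edges of $F$;
\item\label{kb} the edges from a hub to a child that is not a hub;
\item\label{kc} the $K-1$ edges from a hub to its parent.
\end{enumerate}
The edges of kind~\ref{ka} have distinct lengths, with types in $\{0,1,2\}$. An edge of kind~\ref{kb} from a hub $h$ to its child $v$ will have length $f(v)-f(h)$. This length has type $h$, and it is different for different children of $h$. Thus the edges of kinds~\ref{ka} and~\ref{kb} will have distinct lengths however we label the hubs.

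Put $f(v_0)=0$ and consider the other hubs in order of their distance from $v_0$. Let $h$ be the current hub and let $u$ be its parent. Call $j\in[R]$ \emph{safe} if $|f(u)-jp|$ cannot be the length of an edge of kind~\ref{ka} or~\ref{kb}, whatever labels the unlabelled hubs receive. We check that more than $3K$ values of $j$ are safe.
\begin{itemize}
\item If $u$ is a hub, then $\tau(f(u)-jp)=*$, so every $j$ is safe.
\item If $u$ is a non-root vertex of $F$, then $f(u)-jp$ has type $t(u)\in\{0,1,2\}$. So $j$ is safe whenever the \emph{length} $f(u)-jp$ was not consumed in Stage~1.
\item If $u$ is a root of $F$, then its parent $h'$ is a hub that is already labelled, and $f(u)-jp$ has type $h'$. The only possible clash is with $f(v)-f(h')$ for a child $v\in V(F)$ of $h'$. So $j$ is safe whenever the \emph{label} $f(u)+f(h')-jp$ was not consumed in Stage~1.
\end{itemize}
In each of the last two cases, the $R$ resources in question form a member of $\cA$, because $Rp<s<f(u)\le N-s$. This gives the required number of safe values.

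For fewer than $K$ values of $j$, the label $jp$ is already in use. For fewer than $2K$ values, $|f(u)-jp|$ is the length of an earlier edge of kind~\ref{kc}. Choose any other safe $j$ and put $f(h)=jp$. When all hubs have been treated, $f$ is a rainbow labelling of $T$ with labels in $[0,N-s]$.

\medskip\noindent\textbf{Stage 3.}
Let $\Gamma=\{x\in[N-s]\colon\tau(x)\ne*\}$. The labels of all vertices of $F$ and the lengths of at least $n-K$ edges of $T$ belong to $\Gamma$. By~\eqref{eq:density}, the set of integers with $\tau(x)\ne*$ has density at most $n/m+7\eps$. Since $N-s\le m+s+2\ell\le2n$ and $s^2/m\ge18\eps n$, we get
\begin{equation}
\label{eq:Gamma}
|\Gamma|\le\Big(\frac nm+7\eps\Big)(m+s+2\ell)+p\le n+s-\frac{s^2}{m}+17\eps n\le n+s-2K.
\end{equation}

Join a new vertex $w$, labelled $N$, to $v_0$. For each $x\in[s-1]$ that is not the label of a hub, join a new leaf labelled $x$ to $w$. The $s-K+1$ edges at $w$ have distinct lengths greater than $N-s$, so the labelling of the resulting tree $T'$ is rainbow. We verify the condition of Lemma~\ref{lem:complete} for each $d\in[N]$.

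If $d\le s$, then all of $0,\dotsc,d-1$ are labels. So exactly $e(T')+1-d$ vertices have label at least $d$, and at least that many edges have length at least $d$. If $d>N-s$, then only $w$ has label at least $d$, and the edge $v_0w$ has length $N$. Finally, let $s<d\le N-s$ and put $\gamma=|\Gamma\cap[d-1]|$. At most $1+|\Gamma|-\gamma$ vertices have label at least $d$, and at least $(s-K+1)+(n-K)-\gamma$ edges have length at least $d$. The condition now follows from~\eqref{eq:Gamma}.

Hence $T'$ extends to a gracefully labelled tree with $N$ edges in which $v_0$ is labelled $0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}
\label{sec:main}

Throughout this section, let
\[
\Delta=\eps^{23}N,\qquad\kappa=\eps^{-3}/N,\qquad\beta=\Delta\kappa=\eps^{20},\qquad W=4/\eps,\qquad\text{and}\qquad\eta=\eps^2.
\]
As $\Delta\ge1$, we have $\kappa\le\beta$. So~\ref{S2} bounds all values of all $q_v$ by $\beta$. We order the vertices of $F$ as $v_1,v_2,\dotsc$, with parents before children, and label $v_i$ in step $i$. We write $y_v$ for the label given to the parent of $v$, with $y_v=0$ if $v$ is a root.

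Following~\cite{FS}, imagine that each resource $r$ has a clock whose alarm is set to a uniformly random time in $[0,1]$, and that $r$ is consumed when the alarm rings. Suppose that the clock shows $c_r$ and has not yet rung. Advancing it by $\delta$ makes it ring with probability $\delta/(1-c_r)$. In other words, consuming $r$ with probability $\pi$ costs $(1-c_r)\pi$ units of time. We shall show that the final reading of each clock is at most about the total load on its resource, so that no clock runs out of time.

The alarms serve only as motivation, and the formal argument uses only the readings. Define the \emph{weight} of $r$ by
\[
M_r=\frac{\ind[\text{$r$ has not been consumed}]}{1-c_r},
\]
and write $M(S)=\prod_{r\in S}M_r$ for a set $S$ of resources. We shall follow these polynomials in the weights:
\begin{align*}
Z_{v,y}&=\sum_xq_v(y,x)\,M(S(y,x)), & Z_A&=\frac1{|A|}\sum_{r\in A}M_r,\\
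a_{v,y,r}&=\sum_{x\colon r\in S(y,x)}q_v(y,x)\,M(S(y,x)\setminus\{r\}), & \Lambda_{v,z,r}&=\sum_yq_u(z,y)\,M(S(z,y))\,a_{v,y,r}.
\end{align*}
Here $y\in Y_v$ and $A\in\cA$. The last polynomial is defined when $v$ has a parent $u$ and $z\in Y_u$. Roughly speaking, $a_{v,y,r}$ is the time for which $v$ runs the clock of $r$ when $y_v=y$, and $\Lambda_{v,z,r}$ is the forecast of this time made just before $u$ is labelled. Call the state of the algorithm \emph{good} if
\begin{enumerate}[label={\rm(G\arabic*)}]
\item\label{G1} all $Z_{v,y}$ and all $Z_A$ are at least $1-\eta$;
\item\label{G2} $\Lambda_{v,z,r}\le\lambda_v(r)+\eta/N$ for all $v$, $z$, and $r$;
\item\label{G3} $c_r\le1-\eps/2$ for all $r$.
\end{enumerate}

\smallskip\noindent\textbf{Algorithm.}
Start with $c_r=0$ for all $r$ and with no resource consumed. For $i=1,\dotsc,|V(F)|$, perform the following \emph{step} with $v=v_i$.
\begin{enumerate}
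\item If the state is not good, then stop. In that case, step $i$ and all later steps are not executed.
\item Choose a label $x$ with probability $q_v(y_v,x)\,M(S(y_v,x))/Z_{v,y_v}$. Give $v$ this label and consume the set $U_i=S(y_v,x)$.
\item For every resource $r$, let $\pi_r^i$ be the probability that $r\in U_i$, given the earlier steps, and replace $c_r$ with $c_r+(1-c_r)\pi_r^i$.
\end{enumerate}

A consumed resource has weight zero, so it is never consumed again. Each vertex consumes only resources from its pool. In a good state, $M_r\le2/\eps$ and $Z_A\ge1/2$, so at least $\eps|A|/4$ elements of each $A\in\cA$ are unconsumed. Initially, all weights equal $1$, so $Z_{v,y}=Z_A=1$ and $\Lambda_{v,z,r}\le\lambda_v(r)$, and the state is good. It therefore suffices to prove the following lemma.

\begin{lemma}
\label{lem:good}
With positive probability, the state is good after every executed step.
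\end{lemma}

Let $\FF_i$ be the $\sigma$-algebra generated by the first $i$ steps and let $M_r^i$ be the weight of $r$ after step $i$. For distinct resources $r$ and $r'$, let $\pi^i_{r,r'}=\Pr(r,r'\in U_i\mid\FF_{i-1})$. If step $i$ is not executed, we put $U_i=\emptyset$ and $\pi_r^i=0$ and leave the weights unchanged. Let $\tM_r^i=M_r^{i-1}/(1-\pi_r^i)$. This quantity is $\FF_{i-1}$-measurable, and the update rule says that
\begin{equation}
\label{eq:update}
M_r^i=\tM_r^i\cdot\ind[r\notin U_i].
\end{equation}

We shall use two observations repeatedly.
\begin{enumerate}[label={\rm(O\arabic*)}]
\item\label{O1} For fixed $y$, each resource belongs to $S(y,x)$ for at most two values of $x$.
\item\label{O2} For distinct $r$ and $r'$, at most two pairs $(y,x)$ satisfy $S(y,x)=\{r,r'\}$, and they have the same $x$. As no label is used twice, in any run at most $2\Delta$ vertices $v$ have $S(y_v,x)=\{r,r'\}$ for some $x$, and none of them is a root.
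\end{enumerate}

\begin{claim}
\label{cl:basic}
In every run of the algorithm, all distinct resources $r$ and $r'$ satisfy
\begin{enumerate}[label={\rm(\roman*)}]
\item\label{b1} $\pi_r^i\le\beta W^2\le\eta$ and $\tM_r^i\le W$ for all $i$;
\item\label{b2} $\sum_i\tM_r^i\pi_r^i\le W$;
\item\label{b3} $\sum_i\pi^i_{r,r'}\le\beta W^2$.
\end{enumerate}
\end{claim}

\begin{proof}
At the start of an executed step, all weights are at most $W/2$ and $Z_{v,y_v}\ge1/2$. So the label $x$ is chosen with probability at most $q_v(y_v,x)W^2/2$. Together with~\ref{O1}, this gives~\ref{b1}. Together with~\ref{O2}, it bounds the sum in~\ref{b3} by $2\Delta\cdot\kappa W^2/2=\beta W^2$. For~\ref{b2}, note that $\tM_r^i\pi_r^i=\tM_r^i-M_r^{i-1}$. By~\eqref{eq:update}, these terms telescope up to the step in which $r$ is consumed, if there is one, and they vanish afterwards.
\end{proof}

By~\eqref{eq:update}, each weight is a martingale. Products of weights need not be, but the next lemma shows that the error is negligible for the polynomials that we follow. We defer its proof to the end of the section.

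\begin{lemma}
\label{lem:key}
Let $B>0$. For each step $i$ and each set $S$ of at most three resources, let $b_i(S)\ge0$ be $\FF_{i-1}$-measurable, and put $b(S)=\max_ib_i(S)$. Suppose that in every run,
\[
\sum_Sb(S)\le B\qquad\text{and}\qquad\sum_{S\ni r}b(S)\le2\beta B\quad\text{for every resource }r.
\]
Then with probability at least $1-N^{-4}$, for all $j$,
\[
\bigg|\sum_{i\le j}\sum_Sb_i(S)\big(M^i(S)-M^{i-1}(S)\big)\bigg|\le\eps^6B.
\]
\end{lemma}

When the coefficients do not depend on $i$, the conclusion says that the polynomial $\sum_Sb(S)M(S)$ stays within $\eps^6B$ of its initial value.

\begin{proof}[Proof of Lemma~\ref{lem:good}]
We shall exclude $O(N^3)$ events, each of probability at most $N^{-4}$.

By~\ref{O1} and the bound $|A|\ge1/\beta$, Lemma~\ref{lem:key} applies to each $Z_{v,y}$ and each $Z_A$ with $B=1$. We may thus assume that~\ref{G1} holds at all times.

Next, expand $\Lambda_{v,z,r}$ as a sum over pairs $(y,x)$ with $r\in S(y,x)$. By~\ref{S1}, each nonzero term is $q_u(z,y)q_v(y,x)$ times the product of the weights of at most three \emph{distinct} resources. Each coefficient is at most $\beta\kappa$, and by~\ref{O1} the coefficients add up to at most $2\kappa$. A resource in the pool of $u$ occurs in at most four terms, by two applications of~\ref{O1}. A resource in the pool of $v$ occurs in at most two terms, by~\ref{O2}. So Lemma~\ref{lem:key} applies with $B=2\kappa$. Since $2\kappa\eps^6\le\eta/N$, we may assume that~\ref{G2} holds at all times.

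It remains to bound the clocks. Fix a resource $r$ and an index $j$. The step in which $v$ is labelled advances $c_r$ by $a_{v,y_v,r}/Z_{v,y_v}$ if $r$ is unconsumed at the start of that step, and by zero otherwise. If $v$ is a root, then $a_{v,y_v,r}=\lambda_v(r)$.

Let $V_j$ be the set of non-roots among $v_1,\dotsc,v_j$. For $v\in V_j$, we evaluate the polynomial $a_{v,y_v,r}$ at the weights of three moments. Let $\alpha_v$ be its value at the start of the step of the parent of $v$, let $\alpha_v'$ be its value at the end of that step, and let $\alpha_v''$ be its value at the start of the step of $v$. If step $j$ is executed, then after it,
\begin{equation}
\label{eq:clock}
c_r\le\frac1{1-\eta}\bigg(\sum_{\text{roots }v}\lambda_v(r)+\sum_{v\in V_j}\alpha_v''\bigg).
\end{equation}
We estimate the sums of the $\alpha_v$, the $\alpha'_v$, and the $\alpha''_v$ in turn.

First, let $\zeta_i$ be the sum of $\alpha_v$ over the children $v\in V_j$ of $u=v_i$, with $\zeta_i=0$ if step $i$ is not executed. Then $\zeta_i$ is $\FF_i$-measurable and $0\le\zeta_i\le\Delta\cdot2\kappa\cdot W/2=\beta W$. If step $i$ is executed, then for each such child,
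\[
\Ex[\alpha_v\mid\FF_{i-1}]=\frac{\Lambda_{v,y_u,r}}{Z_{u,y_u}}\le\frac{\lambda_v(r)+\eta/N}{1-\eta},
\]
where the polynomials are evaluated at the start of step $i$. By~\ref{S3}, these bounds add up to at most $1$ over all $v\in V_j$. Lemma~\ref{lem:freedman}, with $a=\beta W$, $\mu=1$, and $t=\eta$, allows us to assume that if step $j$ is executed, then
\begin{equation}
\label{eq:first}
\sum_{v\in V_j}\alpha_v\le\frac1{1-\eta}\bigg(\sum_{v\in V_j}\lambda_v(r)+\eta\bigg)+\eta.
\end{equation}

Second, by Claim~\ref{cl:basic}\ref{b1}, one step multiplies a weight by at most $1/(1-\eta)$. As $a_{v,y_v,r}$ is linear in the weights and has nonnegative coefficients,
\begin{equation}
\label{eq:second}
\alpha_v'\le\frac{\alpha_v}{1-\eta}.
\end{equation}

Third, say that $v\in V_j$ is \emph{waiting} in step $i$ if its parent was labelled before step $i$ and $v$ comes after $v_i$ in the ordering. Let $b_i(\{r'\})$ be the coefficient of $M_{r'}$ in the sum of $a_{v,y_v,r}$ over all vertices $v$ waiting in step $i$, and let $b_i(S)=0$ if $|S|\ne1$. These coefficients are $\FF_{i-1}$-measurable. If step $j$ is executed, then
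\[
\sum_{v\in V_j}(\alpha_v''-\alpha_v')=\sum_{i\le j}\sum_{r'}b_i(\{r'\})\big(M_{r'}^i-M_{r'}^{i-1}\big).
\]
The maximum $b(\{r'\})$ is at most the coefficient of $M_{r'}$ in the sum of $a_{v,y_v,r}$ over all vertices that ever wait. Hence $\sum_{r'}b(\{r'\})\le2\kappa N=2\eps^{-3}$ by~\ref{O1}, and $b(\{r'\})\le2\Delta\kappa=2\beta$ by~\ref{O2}. Lemma~\ref{lem:key}, with $B=2\eps^{-3}$, allows us to assume that if step $j$ is executed, then
\begin{equation}
\label{eq:third}
\sum_{v\in V_j}(\alpha_v''-\alpha_v')\le2\eps^3\le\eta.
\end{equation}

Combining \eqref{eq:clock}--\eqref{eq:third} with~\ref{S3}, we find that after every executed step,
\[
c_r\le\frac{\sum_v\lambda_v(r)+3\eta}{(1-\eta)^3}\le\frac{1-\eps+3\eps^2}{(1-\eps^2)^3}\le1-\frac\eps2.
\]
This is~\ref{G3}. The excluded events have total probability $O(1/N)$, so the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
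Write $\tM^i(S)=\prod_{r\in S}\tM_r^i$. By~\eqref{eq:update},
\[
M^i(S)-M^{i-1}(S)=\tM^i(S)\Big(1-\prod_{r\in S}(1-\pi_r^i)-\ind[S\cap U_i\ne\emptyset]\Big).
\]
Thus the contribution of step $i$ to the sum in the lemma is $\delta_i-(\xi_i-\Ex[\xi_i\mid\FF_{i-1}])$, where
\begin{align*}
\xi_i&=\sum_Sb_i(S)\,\tM^i(S)\,\ind[S\cap U_i\ne\emptyset],\\
\delta_i&=\sum_Sb_i(S)\,\tM^i(S)\Big(1-\prod_{r\in S}(1-\pi_r^i)-\Pr(S\cap U_i\ne\emptyset\mid\FF_{i-1})\Big).
\end{align*}

We begin with the drift terms $\delta_i$. By the Bonferroni inequalities, the bracket in the definition of $\delta_i$ has absolute value at most the sum of $\pi_r^i\pi_{r'}^i+\pi_{r,r'}^i$ over the at most three pairs $\{r,r'\}\subseteq S$. For each such pair, Claim~\ref{cl:basic} gives
\[
\sum_i\tM^i(S)\big(\pi_r^i\pi_{r'}^i+\pi^i_{r,r'}\big)\le W^2\cdot\beta W^2\sum_i\tM_r^i\pi_r^i+W^3\sum_i\pi^i_{r,r'}\le2\beta W^5.
\]
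Therefore, in every run, $\sum_i|\delta_i|\le6\beta W^5B\le\eps^6B/2$.

We turn to the $\xi_i$. Since $|U_i|\le2$, we have $0\le\xi_i\le4\beta BW^3$. By Claim~\ref{cl:basic} again,
\[
\sum_i\Ex[\xi_i\mid\FF_{i-1}]\le\sum_Sb(S)\sum_{r\in S}W^2\sum_i\tM_r^i\pi_r^i\le3BW^3.
\]
By Lemma~\ref{lem:freedman}, the probability that some partial sum of the terms $\xi_i-\Ex[\xi_i\mid\FF_{i-1}]$ exceeds $\eps^6B/2$ in absolute value is at most
\[
2\exp\left(-\frac{\eps^{12}}{192\beta W^6}\right)=2\exp\big(-\Omega(\eps^{-2})\big)\le N^{-4},
\]
where we used $\eps\le(\log N)^{-2}$. This proves the lemma, and with it Theorem~\ref{thm:main}.
\end{proof}

\section{Concluding remarks}
\label{sec:rem}

\begin{itemize}
\item
We have not proved Conjecture~\ref{conj:gtc} itself, even for large trees. Theorem~\ref{thm:super} does end with a graceful labelling, but Lemma~\ref{lem:complete} attaches the last $O(n^{0.995})$ vertices wherever the missing labels and lengths dictate. An exact result along these lines would have to absorb the missing labels and lengths into a prescribed part of the tree.

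\item
The exponent $0.995$ was chosen to keep the estimates short, and we expect that it can be lowered considerably. Our argument relies on slack that dominates random fluctuations, so an error term below $\sqrt n$ would probably need a different approach. It would be interesting to prove that $g(T)\le n+n^{o(1)}$ for all trees with $n$ edges.

\item
The proof of Theorem~\ref{thm:main} uses the function $|x-y|$ only through the observations~\ref{O1} and~\ref{O2}. It may therefore be useful for other labelling problems, such as those in which an edge receives the sum of the labels of its ends. The remaining task in each case is to find a scheme whose total loads are below one.
\end{itemize}

\begin{thebibliography}{99}

\bibitem{AAGH} A.~Adamaszek, P.~Allen, C.~Grosu, and J.~Hladk\'y, \emph{Almost all trees are almost graceful}, Random Structures Algorithms \textbf{56} (2020), 948--987.

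\bibitem{BK} C.~Barrientos and E.~Krop, \emph{Improved bounds for relaxed graceful trees}, Graphs Combin. \textbf{33} (2017), 287--305.

\bibitem{BSVW} J.~Blikstad, O.~Svensson, R.~Vintan, and D.~Wajc, \emph{Online edge coloring is (nearly) as easy as offline}, Proceedings of the 56th ACM Symposium on Theory of Computing, 2024.

\bibitem{FS} A.~Ferber and W.~Samotij, \emph{Packing trees of unbounded degrees in random graphs}, J. Lond. Math. Soc. \textbf{99} (2019), 653--677.

\bibitem{FV} A.~Ferber and V.~Vu, \emph{Packing perfect matchings in random hypergraphs}, Random Structures Algorithms \textbf{52} (2018), 367--378.

\bibitem{Fr} D.~A. Freedman, \emph{On tail probabilities for martingales}, Ann. Probab. \textbf{3} (1975), 100--118.

\bibitem{Gallian} J.~A. Gallian, \emph{A dynamic survey of graph labeling}, Electron. J. Combin., Dynamic Survey DS6.

\bibitem{HH} P.~Hrn\v{c}iar and A.~Haviar, \emph{All trees of diameter five are graceful}, Discrete Math. \textbf{233} (2001), 133--150.

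\bibitem{KS} P.~Keevash and K.~Staden, \emph{Ringel's tree packing conjecture in quasirandom graphs}, arXiv:2004.09947.

\bibitem{LPW} S.~Letzter, A.~Pokrovskiy, and E.~Williams, \emph{On the gracesize of trees}, arXiv:2511.11331.

\bibitem{McD} C.~McDiarmid, \emph{On the method of bounded differences}, Surveys in Combinatorics 1989, Cambridge University Press, 1989, 148--188.

\bibitem{MPS} R.~Montgomery, A.~Pokrovskiy, and B.~Sudakov, \emph{A proof of Ringel's conjecture}, Geom. Funct. Anal. \textbf{31} (2021), 663--720.

\bibitem{Ok} O.~Okechukwu, \emph{Graceful supertrees with at most $2m-\operatorname{diam}(T)$ edges}, arXiv:2611.01340.

\bibitem{Rosa} A.~Rosa, \emph{On certain valuations of the vertices of a graph}, Theory of Graphs (Rome, 1966), Dunod, Paris, 1967, 349--355.

\bibitem{RS} A.~Rosa and J.~\v{S}ir\'a\v{n}, \emph{Bipartite labelings of trees and the gracesize}, J. Graph Theory \textbf{19} (1995), 201--215.

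\bibitem{SRS} G.~Sethuraman, P.~Ragukumar, and P.~J. Slater, \emph{Any tree with $m$ edges can be embedded in a graceful tree with less than $4m$ edges and in a graceful planar graph}, Discrete Math. \textbf{340} (2017).

\bibitem{VB} F.~Van Bussel, \emph{Relaxed graceful labellings of trees}, Electron. J. Combin. \textbf{9} (2002), R4.

\end{thebibliography}

\end{document}
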